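\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}
\def\Im{\operatorname{Im}}
\def\Re{\operatorname{Re}}
\def\dv{\operatorname{div}}
\def\cL{\mathcal L}
\def\cR{\mathcal R}
\def\cJ{\mathcal J}
\def\cT{\mathcal T}
\def\ve{\varepsilon}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title{A Sphere Theorem in CR Geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed, strictly pseudoconvex pseudohermitian manifold of dimension $2m+1\geq 5$ with sufficiently pinched positive Webster holomorphic sectional curvature is contactomorphic to a quotient of the standard sphere by a finite subgroup of $U(m+1)$. The pinching constant depends only on $m$, and nothing is assumed about the torsion. The main step shows that pinching forces the torsion to be small in a Morrey norm. This also gives an asymptotically sharp Lichnerowicz estimate for the sublaplacian with no torsion hypothesis. The sphere theorem is false in dimension $3$.
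\end{abstract}
\maketitle

\section{Introduction}

Two classical ways to recognize the sphere in Riemannian geometry are by the first eigenvalue, as in the Lichnerowicz--Obata theorem, and by curvature pinching. The second goes back to Rauch, Berger and Klingenberg and has the following final form.

\begin{theorem}[Brendle--Schoen \cite{BS}]\label{riem}
A closed Riemannian manifold with sectional curvatures in $(1/4,1]$ is diffeomorphic to a spherical space form.
\end{theorem}

Let $(M^{2m+1},\theta)$ be a closed, connected, strictly pseudoconvex pseudohermitian manifold. Its Tanaka--Webster connection has a curvature $R_{\alpha\bar\beta\rho\bar\sigma}$ and a torsion $A_{\alpha\beta}$. The curvature is determined by the holomorphic sectional curvature
\[
K(Z)=R_{\alpha\bar\beta\rho\bar\sigma}Z^\alpha\overline{Z^\beta}Z^\rho\overline{Z^\sigma},\qquad Z\in T^{1,0}(M),\ |Z|=1 .
\]
The model is $\mathbb S^{2m+1}\subset\mathbb C^{m+1}$ with $\theta_0=i\bar\partial|z|^2$. It has $K=2$ and $A=0$, and the first positive eigenvalue of $-\Delta_b$ is $\lambda_1=m$. The spectral characterization of this model is known. The inequality below is due to Greenleaf \cite{G} and Li--Luk \cite{LL}, in the corrected form of \cite{LW}, and the equality case is due to Li and Wang \cite{LW}.

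\begin{theorem}\label{LW}
If $m\geq2$ and $Ric(X,X)-\frac{m+1}{2}Tor(X,X)\geq(m+1)|X|^2$ on $T^{1,0}(M)$, then $\lambda_1\geq m$. Equality holds only for $(\mathbb S^{2m+1},\theta_0)$.
\end{theorem}

The main point of \cite{LW} is that the vanishing of the torsion is proved rather than assumed. One would like a pinching theorem of the same kind. When $A=0$, He and Sun \cite{HS} classified the simply connected manifolds of positive bisectional curvature; they are spheres. Chang, Chang, Kuo and Lin \cite{CCKL} studied locally spherical CR manifolds under further conditions, including one on derivatives of the torsion. With arbitrary torsion, Tao \cite{T} obtained vanishing theorems for Kohn--Rossi cohomology from a positive curvature operator. In dimension $3$ there are the contact sphere theorems of Etnyre--Komendarczyk--Massot \cite{EKM} and Ge--Huang \cite{GH}, which pinch the curvature of a compatible Riemannian metric, and that of Case--Yang \cite{CY}, which uses the total $Q'$-curvature. Both quantities involve the torsion. To our knowledge, no sphere theorem has been proved from the Webster curvature alone. We prove one here.

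\begin{theorem}\label{Main}
For each $m\geq2$ there is $\ve_m>0$ with the following property. If $1-\ve_m\leq K\leq1$ on $(M^{2m+1},\theta)$, then $(M,\ker\theta)$ is contactomorphic to $\mathbb S^{2m+1}/\Gamma$ with its standard contact structure, where $\Gamma\subset U(m+1)$ is a finite group acting freely.
\end{theorem}

The conclusion cannot be CR equivalence, since all small perturbations of the sphere satisfy the hypothesis after scaling. We actually prove the following quantitative statement, in which $g_\theta$ is the Webster metric.

\begin{theorem}\label{quant}
For each $m\geq2$ there are $\ve_0,C>0$ such that the following hold whenever $|K-2|\leq\ve\leq\ve_0$ on $(M^{2m+1},\theta)$.
\begin{enumerate}
\item[(i)] $\sup_M\int_0^te^{s\Delta_b}|A|^2\,ds\leq C\ve^2\sqrt t$ for $0<t\leq1$.
\item[(ii)] There are a finite group $\Gamma\subset U(m+1)$ acting freely on the sphere and a diffeomorphism $\Phi:M\to\mathbb S^{2m+1}/\Gamma$ with
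\[
|\Phi^*\theta_0-\theta|+|\Phi^*d\theta_0-d\theta|+|\Phi^*g_{\theta_0}-g_\theta|\leq C\ve .
\]
\item[(iii)] $\lambda_1\geq m-C\ve$. If $M$ is simply connected, then also $\lambda_{2m+2}\leq m+C\ve$.
\end{enumerate}
\end{theorem}

Theorem \ref{Main} fails for $m=1$, and it fails in every dimension if $\ve_m$ is replaced by $1/2$. We do not determine the best constant.

The result does not follow from Theorem \ref{riem}. The Riemannian curvature of $g_\theta$ contains first derivatives of $A$, which the hypothesis does not bound, and $M$ may be arbitrarily collapsed. We start instead from a linear subelliptic equation for $A$, whose source is a double divergence of the pinching tensor. The constants in the usual estimates for this equation depend on $A$ itself. To break the circle we work at the scale where $A$ is of unit size and use square roots of the heat kernel as cutoff functions. Their Hessians are controlled by the integral identity behind Theorem \ref{LW}. Once the torsion is small, we deform a natural connection on $\mathbb C\oplus T^{1,0}(M)$ to a flat one. This last strategy is Ruh's \cite{R}; see also \cite{GKR,MR}.

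Section 2 derives the equation for the torsion, and Section 3 contains the heat kernel estimates. In Section 4 we bound the torsion and $\lambda_1$. Theorems \ref{Main} and \ref{quant} are completed in Sections 5 and 6. Section 7 gives the counterexamples.

\section{Preliminaries}

We follow the conventions of \cite{Lee,W} and assume $m\geq2$ until Section 7. Let $H=\ker\theta$ and let $T$ be the Reeb field. We use a local unitary frame $\{T_\alpha\}$ with dual coframe $\{\theta^\alpha\}$, so that $d\theta=i\theta^\alpha\wedge\theta^{\bar\alpha}$, and a real orthonormal frame $\{e_a\}$ of $H$ with dual coframe $\{e^a\}$. Repeated indices are summed. The torsion of the Tanaka--Webster connection is $d\theta\otimes T+\theta\wedge A$, and its curvature forms are
\begin{equation}\label{curv}
\begin{split}
\Omega_\alpha{}^\beta={}&R_{\alpha\bar\beta\rho\bar\sigma}\theta^\rho\wedge\theta^{\bar\sigma}+iA_{\bar\beta\bar\rho}\theta^{\bar\alpha}\wedge\theta^{\bar\rho}-iA_{\alpha\rho}\theta^\rho\wedge\theta^\beta\\
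&+A_{\alpha\rho,\bar\beta}\theta^\rho\wedge\theta-A_{\bar\beta\bar\rho,\alpha}\theta^{\bar\rho}\wedge\theta .
\end{split}
\end{equation}
We need the following Bianchi and commutation identities from \cite[\S2]{Lee}:
\begin{gather}
A_{\alpha\beta,\gamma}=A_{\alpha\gamma,\beta},\label{cod}\\
R_{\alpha\bar\beta\rho\bar\sigma,\gamma}-R_{\alpha\bar\beta\gamma\bar\sigma,\rho}=i\big(A_{\alpha\gamma,\bar\beta}\delta_{\rho\sigma}+A_{\alpha\gamma,\bar\sigma}\delta_{\rho\beta}-A_{\alpha\rho,\bar\beta}\delta_{\gamma\sigma}-A_{\alpha\rho,\bar\sigma}\delta_{\gamma\beta}\big),\label{bia}\\
A_{\alpha\beta,\gamma\bar\sigma}-A_{\alpha\beta,\bar\sigma\gamma}=i\delta_{\gamma\sigma}A_{\alpha\beta,0}+R_{\alpha\bar\rho\gamma\bar\sigma}A_{\rho\beta}+R_{\beta\bar\rho\gamma\bar\sigma}A_{\alpha\rho}.\label{com}
\end{gather}
We also need Greenleaf's identity. It is obtained in \cite[\S3]{LW} by combining the Bochner formula with two integral identities, with weight $c=3m/(4m+2)$. For a real function $u$, let $u^\circ_{\alpha,\bar\beta}$ be the trace-free part of $u_{\alpha,\bar\beta}$. Then
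\begin{equation}\label{green}
\begin{split}
\frac{m^2-1}{2m}\int(\Delta_bu)^2={}&\int(m-1)|u_{\alpha,\beta}|^2+(m+2)|u^\circ_{\alpha,\bar\beta}|^2\\
&+(m-1)\int R_{\alpha\bar\beta}u_{\bar\alpha}u_\beta+(m+1)\Re\big(iA_{\alpha\beta}u_{\bar\alpha}u_{\bar\beta}\big).
\end{split}
\end{equation}

For a section $u$ of a bundle with a metric connection, $\nabla u$ and $\nabla^2u$ denote \emph{horizontal} covariant derivatives. We write $-\dv$ and $\dv^2$ for the formal adjoints of $\nabla$ and $\nabla^2$, and $\Delta=\dv\nabla$. On functions $\Delta=\Delta_b$. The $L^2$ norm is $\|\cdot\|$. Constants $C$ depend only on $m$ unless a subscript indicates otherwise.

The symbols $\cL(U)$ and $U*V$ denote linear and bilinear expressions with universal constant coefficients in unitary frames. Every connection we use differs from the Tanaka--Webster connection by a term with constant coefficients. Hence
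\begin{equation}\label{rules}
\cL(\nabla U)=\dv\cL(U)+\cL(U),\qquad \nabla U*V=\dv(U*V)+U*\nabla V+U*V.
\end{equation}
For the Tanaka--Webster connection itself the last term in each formula is absent.

Define the pinching tensor
\[
S_{\alpha\bar\beta\rho\bar\sigma}=R_{\alpha\bar\beta\rho\bar\sigma}-\delta_{\alpha\beta}\delta_{\rho\sigma}-\delta_{\alpha\sigma}\delta_{\rho\beta}.
\]
From now on $|K-2|\leq\ve$, with $\ve$ small in terms of $m$. Since $S$ has the K\"ahler symmetries, polarization gives $|S|\leq C\ve$. In particular $R_{\alpha\bar\beta}\geq0$.

\begin{proposition}\label{eqA}
We have $A_{\alpha\beta,\bar\gamma}=\cL(\nabla S)$ and
\begin{equation}\label{Aeq}
(m+2-\Delta)A=\dv^2\cL(S)+S*A .
\end{equation}
\end{proposition}

\begin{proof}
Contracting $\rho$ with $\sigma$ in \eqref{bia} gives $mA_{\alpha\gamma,\bar\beta}-A_{\alpha\rho,\bar\rho}\delta_{\gamma\beta}=\cL(\nabla S)$. Contracting $\alpha$ with $\beta$ next gives $(m-1)A_{\gamma\rho,\bar\rho}=\cL(\nabla S)$. The first claim follows.

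Write $\equiv$ for equality modulo $\cL(\nabla^2S)+S*A$, so that $A_{\alpha\beta,\bar\sigma\gamma}\equiv0$. Contract \eqref{com} in two ways, first $\gamma$ with $\sigma$ and then $\beta$ with $\sigma$. Using \eqref{cod} in the second contraction, we get
\[
A_{\alpha\beta,\gamma\bar\gamma}\equiv imA_{\alpha\beta,0}+2(m+1)A_{\alpha\beta},\qquad
A_{\alpha\beta,\gamma\bar\gamma}\equiv iA_{\alpha\beta,0}+(m+3)A_{\alpha\beta}.
\]
Eliminating $A_{\alpha\beta,0}$ yields $(m-1)A_{\alpha\beta,\gamma\bar\gamma}\equiv(m-1)(m+2)A_{\alpha\beta}$. Since $\Delta A_{\alpha\beta}=A_{\alpha\beta,\gamma\bar\gamma}+A_{\alpha\beta,\bar\gamma\gamma}$, this is \eqref{Aeq}.
\end{proof}

\section{Estimates on the heat kernel}

Let $P_t=e^{t\Delta}$, acting on functions or on sections. It has a smooth kernel, the scalar kernel $p_t$ is positive, and $|P_tu|\leq P_t|u|$ by the maximum principle. For $0<\ell\leq1$ define
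\[
[u]_\ell^2=\sup_{0<t\leq\ell}\frac1{\sqrt{t\ell}}\sup_M\int_0^tP_s|u|^2ds,\qquad \kappa(f)=\sup_M\int_0^1P_s|f|\,ds .
\]
These are norms of Morrey and Kato type; compare the use of the Kato class in \cite{Ca}. We abbreviate $[u]=[u]_1$. Note that $[u]_\ell\leq\|u\|_\infty$ and $\kappa(|u|^2)\leq[u]^2$.

For a function $q\geq0$ we have $(\tau^{-1}-\Delta)^{-1}q\leq2\sup_M\int_0^\tau P_sq\,ds$. By Schur's test, the same number bounds $q^{1/2}(\tau^{-1}-\Delta)^{-1}q^{1/2}$ on $L^2$. Together with Kato's inequality this gives, for any section $\psi$,
\begin{equation}\label{kato}
\int q|\psi|^2\leq2\Big(\sup_M\int_0^\tau P_sq\,ds\Big)\big(\|\nabla\psi\|^2+\tau^{-1}\|\psi\|^2\big).
\end{equation}
In particular,
\begin{equation}\label{form}
\big\||u|\psi\big\|\leq C(\ell/\tau)^{1/4}[u]_\ell\big(\|\psi\|+\sqrt\tau\|\nabla\psi\|\big),\qquad0<\tau\leq\ell .
\end{equation}

Throughout this section we fix $\ell\in(0,1]$ with
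\begin{equation}\label{hyp}
\ell\,[A]_\ell\leq1 .
\end{equation}
We consider Euclidean bundles $V$ of rank at most $C$, with a metric connection whose curvature on $H\times H$ is bounded by $C(1+|A|)$. By \eqref{curv}, horizontal tensor bundles are of this kind. No constant will depend on $\ell$.

\begin{lemma}\label{H2}
For a section $\psi$ of $V$,
\[
\|\nabla^2\psi\|\leq C\big(\|\Delta\psi\|+\ell^{-1/2}\|\nabla\psi\|+\ell^{-1}\|\psi\|\big).
\]
For functions the last term can be omitted.
\end{lemma}

\begin{proof}
The first step is the Graham--Lee argument \cite{GL}. Put $a=\psi_{\alpha,\bar\alpha}$ and $b=\psi_{\bar\alpha,\alpha}$, so that $a+b=\Delta\psi$. Write $\approx$ for equality modulo $\Omega*\nabla\psi+\nabla(\Omega*\psi)$, where $\Omega$ is the horizontal curvature of $V$ or $H^*\otimes V$. For functions the second kind of term does not occur. The Ricci identities give
\begin{gather*}
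\psi_{\alpha,\bar\beta\beta}\approx b_\alpha+i\psi_{0,\alpha}\approx b_\alpha+\tfrac1m(a-b)_\alpha,\\
\psi_{\alpha,\beta\bar\beta}\approx a_\alpha+i\psi_{\alpha,0},\qquad\psi_{\alpha,\beta\bar\beta}\approx\psi_{\alpha,\bar\beta\beta}+im\psi_{\alpha,0}.
\end{gather*}
Eliminate $\psi_{\alpha,0}$, pair with $\psi_\alpha$ and integrate by parts. This yields
\begin{align*}
\|\psi_{\alpha,\bar\beta}\|^2&=\tfrac1m\|a\|^2+\tfrac{m-1}m\Re\langle a,b\rangle+O(\mathcal E),\\
(m-1)\|\psi_{\alpha,\beta}\|^2&=m\|a\|^2-\|\psi_{\alpha,\bar\beta}\|^2+O(\mathcal E),
\end{align*}
where $\mathcal E=\int(1+|A|)(|\nabla\psi|^2+|\psi||\nabla^2\psi|)$, without the second summand for functions. Since $|\psi_{\alpha,\bar\beta}|^2\geq|a|^2/m$, the first line gives $\Re\langle a,b\rangle\geq-C\mathcal E$. Hence $\|a\|^2+\|b\|^2\leq\|\Delta\psi\|^2+C\mathcal E$, and so $\|\nabla^2\psi\|^2\leq C(\|\Delta\psi\|^2+\mathcal E)$.

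By \eqref{form} and \eqref{hyp}, $\|(1+|A|)\chi\|\leq C(\ell^{-1}\|\chi\|+\ell^{-1/2}\|\nabla\chi\|)$. Apply this to $\chi=\psi$ and $\chi=\nabla\psi$, and absorb $\|\nabla^2\psi\|$ by Young's inequality.
\end{proof}

Fix $x\in M$ and set
\[
\varphi=\sqrt{p_t(x,\cdot)},\qquad X=|\nabla\varphi|^2/\varphi .
\]
Then $\|\varphi\|=1$ and $\partial_t\varphi=\Delta\varphi+X$. The next lemma is the Bakry--\'Emery computation of the decay of Fisher information \cite{BE}, with \eqref{green} in place of a pointwise Bochner inequality.

\begin{lemma}\label{fisher}
For all $t>0$ we have $\|\nabla\varphi\|^2\leq C(t^{-1}+[A]_\ell)$. For $t\leq\ell$,
\[
\int_{t/2}^{2t}\big(\|\nabla^2\varphi\|^2+\|X\|^2\big)ds\leq C/t .
\]
\end{lemma}

\begin{proof}
Where $\nabla\varphi\neq0$, put $\nu=\nabla\varphi/|\nabla\varphi|$ and $Z=\nabla^2\varphi(\nu,\nu)-\frac1{2m}\Delta\varphi$. Put $Z=0$ elsewhere. From $\int\dv(X\nabla\varphi)=0$ we get
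\begin{equation}\label{XZ}
\frac{m+1}m\int X\Delta\varphi=\int(X^2-2XZ)\geq-\int Z^2 .
\end{equation}
The equality also shows that $\|X\|\leq C\|\nabla^2\varphi\|$. In a frame with $\nu=(T_1+T_{\bar1})/\sqrt2$ we have $Z=\Re\varphi_{1,1}+\varphi^\circ_{1,\bar1}$ and $|\varphi^\circ_{1,\bar1}|^2\leq\frac{m-1}m|\varphi^\circ_{\alpha,\bar\beta}|^2$. Therefore
\[
Z^2\leq\Big(\frac1{m-1}+\frac{m-1}{m(m+2)}\Big)\Big((m-1)|\varphi_{\alpha,\beta}|^2+(m+2)|\varphi^\circ_{\alpha,\bar\beta}|^2\Big).
\]
Now \eqref{green}, \eqref{XZ} and $R_{\alpha\bar\beta}\geq0$ give
\[
\int X\Delta\varphi\geq-\gamma\|\Delta\varphi\|^2-C\int|A||\nabla\varphi|^2,\qquad\gamma=\frac12+\frac{(m-1)^2}{2m(m+2)}<1 .
\]
Let $I(t)=\|\nabla\varphi\|^2$. By \eqref{form} and Lemma \ref{H2},
\[
\int|A||\nabla\varphi|^2\leq C[A]_\ell\big(I+\sqrt{\ell I}\,\|\Delta\varphi\|\big).
\]
Since $I'=-2\int\Delta\varphi(\Delta\varphi+X)$, Young's inequality and \eqref{hyp} yield
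\begin{equation}\label{Iode}
I'\leq-(1-\gamma)\|\Delta\varphi\|^2+C[A]_\ell I .
\end{equation}
We also have $I=-\langle\varphi,\Delta\varphi\rangle\leq\|\Delta\varphi\|$. Thus $I'\leq-\frac{1-\gamma}2I^2$ whenever $I$ exceeds a large multiple of $[A]_\ell$, which proves the first claim. For the second, integrate \eqref{Iode} over $[t/2,2t]$ and use Lemma \ref{H2} and $[A]_\ell\leq1/t$.
\end{proof}

\begin{lemma}\label{kernel}
Let $W$ and $U$ be sections of $H^*\otimes V$ and $H^*\otimes H^*\otimes V$. At every point of $M$,
\begin{align}
\int_t^{2t}|P_s\dv W|\,ds&\leq C(1+t[A]_\ell)^{1/2}\Big(\int_t^{2t}P_s|W|^2ds\Big)^{1/2}&&(t>0),\label{k1}\\
\int_t^{2t}|P_s\dv^2U|\,ds&\leq C(\ell/t)^{1/4}[U]_\ell&&(0<t\leq\ell).\label{k2}
\end{align}
\end{lemma}

\begin{proof}
Fix a unit vector $v\in V_x$ and define the section $k_t$ by $\langle P_tu(x),v\rangle=\int\langle k_t,u\rangle$. Then $\partial_tk=\Delta k$ and $|k|\leq\varphi^2$. By integration by parts and Cauchy--Schwarz, it suffices to prove
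\begin{equation}\label{kk}
\int_t^{2t}\|\varphi^{-1}\nabla k\|^2ds\leq C(1+t[A]_\ell),\qquad\int_t^{2t}\|\varphi^{-1}\nabla^2k\|^2ds\leq\frac Ct\quad(t\leq\ell).
\end{equation}
Put $\psi=k/\varphi$ and $Y=|\nabla\psi|^2/\varphi$. Then $|\psi|\leq\varphi$ and
\[
\partial_t\psi=\Delta\psi+2\varphi^{-1}\nabla\varphi\cdot\nabla\psi-\varphi^{-1}X\psi .
\]
It follows that $\frac d{dt}\|\psi\|^2=-2\|\nabla\psi-\varphi^{-1}\nabla\varphi\otimes\psi\|^2$. As $\|\psi\|\leq1$, Lemma \ref{fisher} gives $\int_t^{2t}\|\nabla\psi\|^2ds\leq C(1+t[A]_\ell)$. The first bound in \eqref{kk} follows, because $|\nabla k|/\varphi\leq|\nabla\psi|+|\nabla\varphi|$.

Next,
\[
\|Y\|^2=-\int\big\langle\psi,\dv(\varphi^{-2}|\nabla\psi|^2\nabla\psi)\big\rangle\leq C\int Y|\nabla^2\psi|+2\int X^{1/2}Y^{3/2}.
\]
By Lemma \ref{H2} and $\|\nabla\psi\|^2\leq\|\Delta\psi\|$, this implies
\[
\|Y\|+\|\nabla^2\psi\|\leq C\big(\|\Delta\psi\|+\|X\|+\ell^{-1}\big).
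\]
Since $|\partial_t\psi-\Delta\psi|\leq2\sqrt{XY}+X$, we obtain
\[
\frac d{dt}\|\nabla\psi\|^2\leq-\|\Delta\psi\|^2+C\|X\|(\|X\|+\|Y\|)\leq-\frac12\|\Delta\psi\|^2+C(\|X\|^2+\ell^{-2}).
\]
For $t\leq\ell$, choose a time in $[t/2,t]$ at which $\|\nabla\psi\|^2\leq C/t$, and integrate from there to $2t$. By Lemma \ref{fisher}, $\int_t^{2t}\|\Delta\psi\|^2ds\leq C/t$. The second bound in \eqref{kk} now follows from $|\nabla^2k|/\varphi\leq|\nabla^2\psi|+2\sqrt{XY}+|\nabla^2\varphi|$.
\end{proof}

The following proposition takes the place of the Calder\'on--Zygmund estimate.

\begin{proposition}\label{CZ}
If $\mu>0$, $U$ is smooth and $u=(\mu-\Delta)^{-1}\dv^2U$, then $[u]_\ell\leq C_\mu\ell^{-1}[U]_\ell$.
\end{proposition}

\begin{proof}
Constants in this proof may depend on $\mu$. Let $t\leq\ell$, and let $\vartheta\in(0,1)$ be a number to be chosen. Put
\[
N=\ell^{-1}[U]_\ell,\quad\tau=\vartheta t,\quad\rho=(\ell/\tau)^{1/4},\quad v=(\mu+\tau^{-1}-\Delta)^{-1}\dv^2U .
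\]
We have $u-v=\int_0^\infty e^{-\mu s}(1-e^{-s/\tau})P_s\dv^2U\,ds$. By \eqref{k2}, the dyadic intervals in $(0,\ell]$ contribute at most $C\rho[U]_\ell$ in total. Since $P_s$ contracts the sup norm, the interval $[j\ell,(j+1)\ell]$ with $j\geq1$ contributes at most $Ce^{-\mu j\ell}[U]_\ell$. Hence
\begin{equation}\label{low}
\|u-v\|_\infty\leq C\rho N .
\end{equation}
By \eqref{form} and \eqref{low}, the function $w=|U|+|v|$ satisfies
\begin{equation}\label{wform}
\|w\chi\|\leq C\rho\,(N+[u]_\ell)\big(\|\chi\|+\sqrt\tau\|\nabla\chi\|\big)
\end{equation}
for every section $\chi$.

Take $\varphi=\sqrt{p_s(x,\cdot)}$ with $s\in[t,2t]$, and put
\[
n=\|\varphi v\|,\qquad\psi=(\mu+\tau^{-1}-\Delta)^{-1}(\varphi v),\qquad\omega=\sqrt\tau\|\nabla\varphi\|+\tau\|\nabla^2\varphi\| .
\]
The spectral theorem and Lemma \ref{H2} give $\|\psi\|\leq\tau n$, $\|\nabla\psi\|\leq\sqrt\tau n$ and $\|\nabla^2\psi\|\leq Cn$. Testing the equation for $v$ with $\varphi\psi$, we find
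\begin{align*}
n^2&=\langle U,\nabla^2(\varphi\psi)\rangle+\langle v,2\nabla\varphi\cdot\nabla\psi+\psi\Delta\varphi\rangle\\
&\leq\big\||U|\varphi\big\|\,\|\nabla^2\psi\|+C\|w\nabla\varphi\|\,\|\nabla\psi\|+C\|w\psi\|\,\|\nabla^2\varphi\|\\
&\leq C\rho\big(N+\omega(N+[u]_\ell)\big)n,
\end{align*}
by \eqref{form} and \eqref{wform}. Lemma \ref{fisher} gives $\int_t^{2t}\omega^2ds\leq C\vartheta t$. Since $n^2=P_s|v|^2(x)$, we conclude with \eqref{low} that
\[
\int_t^{2t}P_s|u|^2(x)\,ds\leq C\sqrt{t\ell}\,\big(\vartheta^{-1/2}N^2+\vartheta^{1/2}[u]_\ell^2\big).
\]
Summing over dyadic intervals gives $[u]_\ell^2\leq C(\vartheta^{-1/2}N^2+\vartheta^{1/2}[u]_\ell^2)$. As $u$ is smooth, $[u]_\ell$ is finite, and the last term is absorbed for small $\vartheta$.
\end{proof}

For sources of lower order we use the norm
\[
\tn u=\|u\|_\infty+\kappa(|\nabla u|^2)^{1/2}.
\]

\begin{proposition}\label{sup}
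Suppose \eqref{hyp} holds with $\ell=1$. Then, for $\mu>0$ and smooth $W,f$,
\begin{equation}\label{s1}
\tn{(\mu-\Delta)^{-1}(\dv W+f)}\leq C_\mu\big([W]+\kappa(f)\big).
\end{equation}
For $0<\mu\leq1$, with $C$ independent of $\mu$,
\begin{equation}\label{s2}
\tn{\mu(\mu-\Delta)^{-1}\dv W}\leq C(\mu+[A])^{1/2}\|W\|_\infty .
\end{equation}
\end{proposition}

\begin{proof}
Summing \eqref{k1} over dyadic intervals gives $\int_0^1|P_s\dv W|ds\leq C[W]$. The sup bound in \eqref{s1} follows from $(\mu-\Delta)^{-1}=\int_0^\infty e^{-\mu s}P_s\,ds$ and the contraction property. For \eqref{s2}, estimate \eqref{k1} bounds the sup norm by
\[
C\mu\sum_{t\in2^{\mathbb Z}}e^{-\mu t}(t+t^2[A])^{1/2}\|W\|_\infty\leq C(\mu+[A])^{1/2}\|W\|_\infty .
\]
Finally, if $(\mu-\Delta)u=\dv W+f$, then
\[
|\nabla u|^2\leq\Delta|u|^2+2\dv\langle u,W\rangle+|W|^2+2|u||f| .
\]
Applying $\int_0^1P_s\,ds$ gives $\kappa(|\nabla u|^2)^{1/2}\leq C(\|u\|_\infty+[W]+\kappa(f))$, with $C$ independent of $\mu$. This completes both estimates.
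\end{proof}

\section{The estimates on the torsion and on $\lambda_1$}

We can now prove part (i) of Theorem \ref{quant}.

\begin{theorem}\label{tors}
We have $[A]\leq C\ve$.
\end{theorem}

\begin{proof}
The function $h(\ell)=\ell[A]_\ell$ is continuous on $(0,1]$. It tends to $0$ as $\ell\to0$, because $A$ is bounded. Suppose $h(\ell)\leq1$, so that Section 3 applies. By Jensen's inequality, $(m+2)(m+2-\Delta)^{-1}$ does not increase $[\,\cdot\,]_\ell$. Hence \eqref{Aeq} and Proposition \ref{CZ} give
\[
[A]_\ell\leq C\ell^{-1}\ve+C\ve[A]_\ell .
\]
For small $\ve$, therefore, $h(\ell)\leq1$ implies $h(\ell)\leq2C\ve\leq1/2$. By continuity this bound holds on all of $(0,1]$.
\end{proof}

From now on we use the results of Section 3 with $\ell=1$. Let $-\Delta u=\lambda_1u$ with $u\neq0$. By \eqref{form}, Lemma \ref{H2} and Theorem \ref{tors},
\[
\int|A||\nabla u|^2\leq C\ve\|\nabla u\|\big(\|\nabla u\|+\|\nabla^2u\|\big)\leq C\ve\big(1+\sqrt{\lambda_1}\big)\|\nabla u\|^2 .
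\]
We have $R_{\alpha\bar\beta}\geq(m+1-C\ve)\delta_{\alpha\beta}$ and $\int(\Delta u)^2=2\lambda_1\int u_\alpha u_{\bar\alpha}$. So \eqref{green} gives $\lambda_1\geq m-C\ve(1+\sqrt{\lambda_1})$, and hence
\begin{equation}\label{l1}
\lambda_1\geq m-C\ve .
\end{equation}

\section{The sphere theorem}

Let $E=\mathbb Ce\oplus T^{1,0}(M)$, with the Hermitian metric for which $e,T_1,\dots,T_m$ is a unitary frame. Define a unitary connection $D$ on $E$ by
\begin{equation}\label{D}
De=i\theta\otimes e+\theta^\alpha\otimes T_\alpha,\qquad DT_\alpha=\omega_\alpha{}^\beta\otimes T_\beta+i\theta\otimes T_\alpha-\theta^{\bar\alpha}\otimes e,
\end{equation}
where $\omega_\alpha{}^\beta$ are the Tanaka--Webster connection forms. On the sphere, $D$ is the trivial connection on $\mathbb C^{m+1}$ and $e$ is the position vector. Let $\mathfrak g$ be the bundle of skew-Hermitian endomorphisms of $E$.

\begin{lemma}\label{mainlem}
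There is a smooth $\mathfrak g$-valued $1$-form $\eta$ such that $D+\eta$ is flat and $|\eta e|\leq C\ve$ everywhere.
\end{lemma}

We prove this in Section 6. Granting it, we finish the proofs of the main results.

\begin{proof}[Proof of Theorems \ref{quant} and \ref{Main}]
On the universal cover $\widetilde M$, trivialize $E$ by a unitary frame which is parallel for $D+\eta$. The section $e$ becomes a map $\Phi:\widetilde M\to\mathbb S^{2m+1}$ with $d\Phi=De+\eta e$. It is equivariant for the holonomy homomorphism $\pi_1(M)\to U(m+1)$. The pullbacks of $\theta_0$, $d\theta_0$ and $g_{\theta_0}+\theta_0^2$ are
\[
\Im\langle d\Phi(v),\Phi\rangle,\qquad2\Im\langle d\Phi(w),d\Phi(v)\rangle,\qquad2\Re\langle d\Phi(w),d\Phi(v)\rangle .
\]
If $d\Phi$ is replaced by $De$, then by \eqref{D} these expressions become $\theta$, $d\theta$ and $g_\theta+\theta^2$. Since $|\eta e|\leq C\ve$, the estimate in (ii) holds on $\widetilde M$.

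Thus $\Phi^*g_{\theta_0}$ is a complete Riemannian metric for which $\Phi$ is a local isometry. So $\Phi$ is a covering map, and hence a diffeomorphism. It follows that the holonomy homomorphism is injective and that its image $\Gamma$ is finite and acts freely. Passing to the quotient proves (ii).

Part (i) and the lower bound in (iii) are Theorem \ref{tors} and \eqref{l1}. If $M$ is simply connected, pull back by $\Phi$ the $(2m+3)$-dimensional space of affine functions on $\mathbb R^{2m+2}$. On the sphere their Rayleigh quotients are at most $m$, so by (ii) they are at most $m+C\ve$ on $M$. The min-max principle gives $\lambda_{2m+2}\leq m+C\ve$.

For Theorem \ref{Main}, scale $\theta$ so that $|K-2|\leq2\ve_m$. By (ii), the forms $\theta+s(\Phi^*\theta_0-\theta)$ for $0\leq s\leq1$, together with their differentials, are uniformly close to $\theta$ and $d\theta$. So they are all contact forms. By Gray's stability theorem, $\Phi$ is isotopic to a contactomorphism.
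\end{proof}

\section{Proof of Lemma \ref{mainlem}}

We write a form as $\omega=\omega_H+\theta\wedge\omega_T$, where $\omega_H$ and $\omega_T$ are horizontal. Let $\Theta$ denote the pair $(S,A)$, so that $[\Theta]\leq C\ve$.

\subsection*{The curvature of $D$}
The connection $D$ is the Tanaka--Webster connection, with $e$ parallel, plus $i\theta+B$. Here $B$ is the parallel horizontal form with $Be=\theta^\alpha\otimes T_\alpha$ and $BT_\alpha=-\theta^{\bar\alpha}\otimes e$. Its curvature is therefore
\[
F=\Omega+i\,d\theta+B\wedge B+\theta\wedge(B\circ A).
\]
The form $i\,d\theta+B\wedge B$ annihilates $e$. It sends $T_\alpha$ to $-(\delta_{\alpha\beta}\theta^\gamma\wedge\theta^{\bar\gamma}+\theta^\beta\wedge\theta^{\bar\alpha})\otimes T_\beta$, which cancels the contribution of $R-S$ to \eqref{curv}. With Proposition \ref{eqA} we obtain
\begin{equation}\label{F}
F_H=\cL(\Theta),\qquad F_T=\cL(\nabla S)+\cL(A),\qquad F_Te=\cL(A).
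\end{equation}
On $\mathfrak g$-valued forms, $\nabla$ and $d$ now denote the operators induced by $D$ and the Tanaka--Webster connection. By \eqref{F}, Section 3 applies to these bundles and to $E$.

\subsection*{A Weitzenb\"ock formula}
On horizontal forms, with $\iota_a$ the interior product by $e_a$, put
\[
d_H=e^a\wedge\nabla_a,\quad\delta_H=-\iota_a\nabla_a,\quad L=d\theta\wedge,\quad\Lambda=L^*,\quad\cJ=d\theta(e_a,e_b)\,e^a\wedge\iota_b .
\]
Let $0<c\leq1/m$ be a constant to be chosen. Acting on the pair $(\omega_H,\omega_T)$, the exterior derivative and our codifferential are
\[
d=\begin{pmatrix}d_H&L\\ \cT&-d_H\end{pmatrix},\qquad
\delta=\begin{pmatrix}\delta_H&-\cJ\\ c\Lambda&-\delta_H\end{pmatrix},\qquad\cT\omega=\nabla_T\omega+A*\omega .
\]
Codifferentials of this kind were used by Baudoin and Grong \cite{BG} for totally geodesic foliations. Set $\Box=d\delta+\delta d$.

Let $\cR$ be the Weitzenb\"ock operator of the Fubini--Study curvature tensor $R-S$. It vanishes on $0$-forms and equals $m+1$ on $1$-forms. On $2$-forms it equals $2(m+1)$ on types $(2,0)$ and $(0,2)$, equals $2m$ on primitive $(1,1)$-forms, and vanishes on $d\theta$. Hence $\cR+cL\Lambda\geq cm$ on $2$-forms.

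\begin{lemma}\label{weit}
With linear expressions $\cL$ independent of $c$, we have
\begin{align*}
(\Box\omega)_H&=(-\Delta+\cR+cL\Lambda)\omega_H+\dv\cL(\omega_T)+\Theta*\omega,\\
(\Box\omega)_T&=(-\Delta+\cR+c\Lambda L)\omega_T+c\dv\cL(\omega_H)+\dv(\Theta*\omega_H)+\Theta*\nabla\omega_H+\Theta*\omega .
\end{align*}
The two maps $\cL$ act only on the form indices and are parallel.
\end{lemma}

\begin{proof}
Let $\Box_H=d_H\delta_H+\delta_Hd_H$. Multiplying the matrices gives
\[
\Box=\begin{pmatrix}\Box_H-\cJ\cT+cL\Lambda&[\delta_H,L]+[\cJ,d_H]\\ [\cT,\delta_H]+c[\Lambda,d_H]&\Box_H-\cT\cJ+c\Lambda L\end{pmatrix}.
\]
By the Ricci identity, \eqref{curv} and \eqref{F},
\[
\Box_H=-\Delta-e^a\wedge\iota_b(\nabla^2_{a,b}-\nabla^2_{b,a})=-\Delta+\cR+\cJ\nabla_T+\Theta*{} .
\]
Since $\cJ$ is parallel, $\nabla_T$ cancels in both diagonal entries. The commutators involving $L$, $\cJ$ and $\Lambda$ are horizontal first order operators with parallel coefficients. Finally, the Ricci identity for the pair $(T,e_a)$, together with \eqref{curv}, Proposition \ref{eqA} and \eqref{F}, gives
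\[
[\cT,\delta_H]\omega_H=\nabla\Theta*\omega_H+\Theta*\nabla\omega_H+\Theta*\omega_H .
\]
Now apply \eqref{rules}.
\end{proof}

\subsection*{Construction of $\eta$}
The curvature of $D+\eta$ is $G=F+d\eta+\eta\wedge\eta$. Let $d^\eta=d+[\eta\wedge\cdot\,]$. We solve
\begin{equation}\label{YM}
\delta G+d^\eta\delta\eta=0,\qquad\text{that is,}\qquad\Box\eta=-\delta F-\delta(\eta\wedge\eta)-[\eta,\delta\eta].
\end{equation}
Here $\delta\eta=\delta_H\eta_H$, $(\eta\wedge\eta)_H=\eta_H*\eta_H$ and $(\eta\wedge\eta)_T=\eta_H*\eta_T$. By \eqref{F}, every term of $-\delta F$ has the form $\dv\cL(\Theta)+\cL(\Theta)$, except for the term
\[
\delta_HF_T=\dv^2\cL(S)+\dv\cL(\Theta)
\]
in the $T$-component. We remove it by setting
\[
b=(cm-\Delta)^{-1}\delta_HF_T,\qquad\eta=\xi+\theta\wedge b .
\]
Propositions \ref{CZ} and \ref{sup} give $[b]\leq C_c\ve$. So the smooth tensor $\Theta'=(\Theta,b)$ satisfies $[\Theta']\leq C_c\ve$. Since $\Lambda L=m$ on $0$-forms, Lemma \ref{weit} turns \eqref{YM} into
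\begin{equation}\label{sys}
\begin{split}
\xi_H&=(m+1-\Delta)^{-1}\big(\dv\cL(\xi_T)+\dv W_1+f_1\big),\\
\xi_T&=(cm-\Delta)^{-1}\big(c\dv\cL(\xi_H)+\dv W_2+f_2\big),
\end{split}
\end{equation}
where
\begin{align*}
W_j&=\cL(\Theta')+\Theta'*\xi+\xi*\xi,\\
f_j&=\cL(\Theta')+\Theta'*\Theta'+\Theta'*\xi+\xi*\xi+\Theta'*\nabla\xi+\xi*\nabla\xi .
\end{align*}

We show that the right side of \eqref{sys} is a contraction. By \eqref{s1}, the map $\xi_T\mapsto(m+1-\Delta)^{-1}\dv\cL(\xi_T)$ has norm at most some $C_0=C_0(m)\geq1$ with respect to $\tn\cdot$. By \eqref{s2}, the map $\xi_H\mapsto c(cm-\Delta)^{-1}\dv\cL(\xi_H)$ has norm at most $C(c+\ve)^{1/2}$. This is at most $1/(16C_0)$ for small $c$ and $\ve$. These two terms together then have norm at most $1/4$ with respect to
\[
\|\xi\|_*=\tn{\xi_H}+4C_0\tn{\xi_T}.
\]
For the remaining terms we use \eqref{s1} and the inequalities
\[
[u*v]\leq C[u]\|v\|_\infty,\qquad\kappa(u*v)\leq C\kappa(|u|^2)^{1/2}\kappa(|v|^2)^{1/2}.
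\]
They show that these terms have norm at most $C_c\ve$ at $\xi=0$, and Lipschitz constant at most $C_c(\ve+r)$ on the ball $\|\xi\|_*\leq r$. Take $r=2C_c\ve$, with $\ve$ small in terms of $c$. Then the right side of \eqref{sys} maps the smooth forms in this ball into the ball and contracts distances by a factor $1/2$.

The iterates of $0$ converge uniformly. Their horizontal derivatives converge in $L^2$, because $\int|f|\leq\kappa(f)\operatorname{Vol}(M)$. The limit $\xi$ is a weak solution with
\begin{equation}\label{xi}
\|\xi\|_*\leq C_c\ve .
\end{equation}
It is bounded, and $\Delta\xi$ equals an expression with smooth coefficients which is polynomial in $\xi$ and affine in $\nabla\xi$. Thus $\nabla\xi\in L^p$ implies $\Delta\xi\in L^p$. The $L^p$ and H\"older regularity theory of Folland and Stein \cite{FS} then shows, by the usual bootstrap, that $\xi$ is smooth. No uniform constants are needed for this step.

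\subsection*{Flatness}
Let $g=\delta\eta$. The Bianchi identity is $d^\eta G=0$, and applying $d^\eta$ to \eqref{YM} gives $d^\eta\delta G=-[G,g]$. Hence
\[
\Box G=-[\eta\wedge\delta G]-\delta[\eta\wedge G]-[G,g].
\]
Pair this with $G_H+c^{-1}\theta\wedge G_T$, use Lemma \ref{weit} and integrate by parts. Since $\delta$ contains only horizontal derivatives, we obtain
\begin{multline*}
\|\nabla G_H\|^2+cm\|G_H\|^2+c^{-1}\big(\|\nabla G_T\|^2+(m+1)\|G_T\|^2\big)\\
\leq C\|\nabla G_H\|\,\|G_T\|+C_c\int w|G|(|G|+|\nabla G|),
\end{multline*}
where $w=|\Theta|+|\eta|+|g|$ and $C$ is independent of $c$. We now fix $c=c(m)$ small enough for the contraction argument and for the first term on the right to be at most half of the left side. By \eqref{xi} and $[\Theta']\leq C\ve$, we have $\kappa(w^2)\leq C\ve^2$. So by \eqref{kato} the last term is at most $C\ve(\|G\|^2+\|\nabla G\|^2)$. For small $\ve$ this forces $G=0$.

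\subsection*{The bound on $\eta e$}
By \eqref{xi}, it remains to bound $be$. We have no pointwise bound on $b$, but the source term for $be$ is of lower order. Indeed, with $\nabla e$ the horizontal part of $De$,
\[
(cm-\Delta)(be)=-\dv(F_Te)+F_T(e_a)\nabla_ae-2\dv(b\nabla e)+b\Delta e .
\]
By \eqref{D}, $\nabla e$ has constant coefficients and $\Delta e=-me$. By \eqref{F} and \eqref{rules}, the right side therefore has the form $\dv\cL(\Theta')+\cL(\Theta')$. Now \eqref{s1} gives $\|be\|_\infty\leq C\ve$, which completes the proof of Lemma \ref{mainlem}. \qed

\section{Remarks on dimension $3$ and on the pinching constant}

For $m\geq1$ consider
\[
M=\{x+iy\in\mathbb C^{m+1}/i\mathbb Z^{m+1}:|x|=1\}\cong\mathbb S^m\times\mathbb T^{m+1},\qquad\theta=x\cdot dy .
\]
Complete $v_0=x$ to a local orthonormal frame $v_0,\dots,v_m$ of $\mathbb R^{m+1}$, and put $\theta^\alpha=v_\alpha\cdot dz/\sqrt2$. Then $d\theta=i\theta^\alpha\wedge\theta^{\bar\alpha}$ and
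\[
d\theta^\beta=\theta^\alpha\wedge\omega_\alpha{}^\beta+\tfrac i2\theta\wedge\theta^{\bar\beta},\qquad\omega_\alpha{}^\beta=dv_\alpha\cdot v_\beta-\tfrac i2\delta_{\alpha\beta}\theta .
\]
It follows that
\[
R_{\alpha\bar\beta\rho\bar\sigma}=\tfrac12(\delta_{\alpha\beta}\delta_{\rho\sigma}+\delta_{\alpha\sigma}\delta_{\rho\beta}-\delta_{\alpha\rho}\delta_{\beta\sigma}),\qquad K(Z)=1-\tfrac12\Big|\sum(Z^\alpha)^2\Big|^2 .
\]

For $m=1$ this is a $3$-torus of constant positive Webster curvature. So Theorem \ref{Main} fails in dimension $3$ for every pinching constant. Correspondingly, the proof of Proposition \ref{eqA} divides by $m-1$.

For $m\geq2$ we have $1/2\leq K\leq1$, while $\pi_1(M)$ is infinite. Thus positivity of $K$ is not enough, and any constant in Theorem \ref{Main} satisfies $\ve_m<1/2$. We do not know whether $1/2<K\leq1$ suffices.

\end{document}
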